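\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ko}{\mathcal{K}_0}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\spt}{\operatorname{spt}}

\title[A Linear Form of the Quantitative Wulff Inequality]{A Linear Form of the Quantitative Wulff Inequality for Arbitrary Surface Tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every convex Wulff shape in $\R^n$, a set with anisotropic isoperimetric deficit $\delta$ is shown to differ from a convex body by at most $Cn^6\delta$ in relative volume, with $C$ universal. The linear rate is optimal, and the convex body can be taken parallel to the Wulff shape. For polytopes, such a bound with a constant depending on the polytope follows from work of Figalli and Zhang.
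\end{abstract}
\maketitle

\section{Introduction}
A crystal at equilibrium minimizes a surface energy whose density depends on the orientation of its boundary \cite{Wulff}. We describe this density, the \textit{surface tension}, as the support function $h_K(\nu)=\max_{x\in K}x\cdot\nu$ of a convex body $K\subset\R^n$, $n\geq2$. The \textit{anisotropic perimeter} of a set $E$ is then
\[
\Phi_K(E)=\int_{\partial^*E}h_K(\nu_E)\,d\HH^{n-1}.
\]
Throughout, $E$ is a set of finite perimeter with $0<|E|<\infty$; our notation is that of \cite{Maggi}. The Wulff inequality
\begin{equation}\label{wulff}
\Phi_K(E)\geq n|K|^{1/n}|E|^{(n-1)/n}
\end{equation}
identifies $K$, the \textit{Wulff shape}, as the minimizer at fixed volume. The low-energy states are the sets with small \textit{deficit}
\[
\delta_K(E)=\frac{\Phi_K(E)}{n|K|^{1/n}|E|^{(n-1)/n}}-1,
\]
and the aim of quantitative stability is to say what these sets look like.

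Following the Euclidean result of \cite{FuMP}, Figalli, Maggi and Pratelli \cite{FMP} proved that $\alpha_K(E)^2\leq C(n)\delta_K(E)$, where
\[
\alpha_K(E)=\min\left\{\frac{|E\Delta(x+rK)|}{|E|}\ :\ x\in\R^n,\ |rK|=|E|\right\}.
\]
Fusco and Julin \cite{FJ} showed that in the Euclidean case the deficit also controls the oscillation of the normal. If $0\in\Int K$ and $\|\cdot\|_K$ is the gauge of $K$, the anisotropic version of their quantity is
\[
\beta_K(E)^2=\min_{y\in\R^n}\frac{\Omega_K(E-y)}{n|K|^{1/n}|E|^{(n-1)/n}},\qquad
\Omega_K(E)=\int_{\partial^*E}\Big(h_K(\nu_E)-\frac{x\cdot\nu_E}{\|x\|_K}\Big)\,d\HH^{n-1}.
\]
Neumayer \cite{Neumayer} bounded $\beta_K^{4n/(n+1)}$ by the deficit for general $K$ and predicted that the right exponent is $2$. She proved this for smooth elliptic surface tensions and for polygons, and DeMason \cite{DeMason} proved it for polytopes in every dimension.

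These results compare $E$ with $K$ itself. In general they cannot locate $E$ with an error smaller than $\sqrt{\delta_K(E)}$, since stretching a ball into an ellipsoid, or a cube into a box, has only a quadratic cost. One would like to know whether \textit{convex} deformations are the only ones that are this cheap.

In the plane one can use the convex hull, which lowers the perimeter of a connected set. For $n\geq3$ it need not, and two cases have been treated by Figalli and Zhang. If $K$ is a polytope and $E$ is close to $K$ with the same volume, they find in \cite{FZ22} a polytope $P$ of that volume, with facets parallel to those of $K$, such that
\begin{equation}\label{FZ}
\Phi_K(E)-\Phi_K(P)\geq c(n,K)\,|E\Delta P|.
\end{equation}
This is the main tool of \cite{DeMason}, where it is noted that the constants of the method degenerate as polytopes approach a smooth body. If $K$ is a ball, they prove in \cite{FZ23} a version of \eqref{FZ} with $P$ convex and with a logarithmic loss, and show that the linear version fails. So for the ball their theorem gives a distance $O(\delta|\log\delta|)$ to the convex sets. For the Brunn--Minkowski inequality, Figalli, van Hintum and Tiba \cite{FHT} proved that the distance to the convex hull is linear in the deficit. That statement does not pass to the limit which yields \eqref{wulff}, because a small distant component enlarges the hull at almost no cost in perimeter.

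Our main result is that the deficit controls the distance to convexity linearly for every Wulff shape, uniformly in the shape. Let $S_K$ be the surface area measure of $K$. We call a convex body \textit{parallel} to $K$ if it is an intersection of half-spaces whose outer normals lie in $\spt S_K$. If $K$ is a polytope, this means a polytope each of whose facet normals is a facet normal of $K$. The letters $C$ and $c$ denote positive universal constants, and $C(n)$ a constant depending only on $n$.

\begin{thm}\label{main}
For every convex body $K\subset\R^n$ and every set of finite perimeter $E$ with $0<|E|<\infty$, there is a convex body $P$ parallel to $K$ with $|P|=|E|$ and
\[
\frac{|E\Delta P|}{|E|}+\delta_K(P)\leq Cn^6\,\delta_K(E).
\]
\end{thm}

The first power of the deficit is optimal, and the constant must grow at least linearly in $n$; see Remark \ref{sharp}. We do not claim that $n^6$ is optimal. Theorem \ref{main} does not contain \eqref{FZ}, since it compares $\Phi_K(E)$ with the minimal energy instead of $\Phi_K(P)$. In view of \cite{FZ23}, some such change is needed in a linear statement that covers all $K$.

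We deduce the theorem from a more precise description, in which one convex body approximates $E$ in the strong sense of \cite{FJ,Neumayer} and has no larger perimeter for any anisotropy.

\begin{thm}\label{structure}
Suppose that $\delta=\delta_K(E)\leq cn^{-5}$. After a translation of $E$, there is a convex body $Q$ with $0\in\Int Q$ such that
\begin{enumerate}[label=\roman*)]
\item $\Phi_L(Q)\leq\Phi_L(E)$ for every convex body $L$;
\item $0\leq|E|-|Q|\leq Cn^4\delta|E|$ and $\delta_K(Q)\leq Cn^4\delta$;
\item $|E\Delta Q|+\Omega_Q(E)\leq Cn^6\delta|E|$.
\end{enumerate}
\end{thm}

There is a converse, given in Remark \ref{converse}. As the deficit tends to zero the constant improves, and convexification costs no energy to leading order.

\begin{thm}\label{asymptotic}
There is $\delta_0(n)>0$ such that, if $\delta=\delta_K(E)\leq\delta_0(n)$, then some convex body $Q$ with $|Q|=|E|$ satisfies
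\[
|E\Delta Q|\leq Cn^2\delta|E|,\qquad \delta_K(Q)\leq\big(1+C(n)\delta^{1/(4n)}\big)\delta.
\]
\end{thm}

In particular, if $\alpha_K^2\leq\kappa\,\delta_K$ holds for convex bodies of small deficit, then $\alpha_K^2\leq(\kappa+o(1))\delta_K$ holds for all sets as $\delta_K\to0$. For every $K$, the best asymptotic constant in the quantitative Wulff inequality is therefore determined by convex bodies.

Theorem \ref{main} also has a formulation with no surface tension in it. By Minkowski's existence theorem there is a convex body $\check E$ whose surface area measure is the image of $\HH^{n-1}|_{\partial^*E}$ under $\nu_E$. The inequality $|\check E|\geq|E|$ is the standard way to extend isoperimetric inequalities from convex to general sets, as in \cite{Zhang}.

\begin{cor}\label{convexification}
For every $E$ there is a convex body $P$ with $|E\Delta P|\leq Cn^6\big(|\check E|-|E|\big)$.
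\end{cor}

One step of the proof yields, as a by-product, the exponent predicted in \cite{Neumayer}. This includes the theorem of \cite{DeMason}.

\begin{cor}\label{strong}
For every $K$ and $E$ we have $\alpha_K(E)^2\leq Cn^5\delta_K(E)$. If a linear image of $K$ lies between the balls $B_1$ and $B_R$, with $R\geq n$, then $\beta_K(E)^2\leq Cn^2R^3\delta_K(E)$. One can take $R=n$ when the centroid of $K$ is the origin.
\end{cor}

We outline the argument, which uses no selection principle. The body $Q$ is chosen to minimize the weighted distance
\begin{equation}\label{defW}
\W(E,Q)=\int_{E\Delta Q}\Big|1-\frac1{\|x\|_Q}\Big|\,dx
\end{equation}
among convex bodies, and is then used as a \textit{new Wulff shape}. If $Q$ is a polytope, $E$ and $Q$ have the same weighted volume in the cone over each facet. An isoperimetric inequality on the facets, whose constant does not depend on their size or shape, then bounds $|E\Delta Q|$ linearly in terms of $\Omega_Q(E)$. Testing the minimality of $Q$ with one step of anisotropic mean curvature flow gives $\Phi_L(Q)\leq\Phi_L(E)$. A quasi-triangle inequality for the deficit transfers the estimates from $Q$ to $K$. The only error left is $\W(E,Q)$, which is of quadratic type and is controlled by mass transport.

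Several of these ideas have precedents. Matching volumes in facet cones comes from \cite{FZ22}. The variational problem for $Q$ is modelled on the log-concave projection of statistics \cite{DSS}, and its use together with a flow on the invariance criteria of \cite{Brezis}. The quasi-triangle inequality is proved by Diskant's method of inner parallel bodies \cite{Diskant}, and it has an analogue in pluripotential theory \cite{BBEGZ}. The transport estimate is an $L^2$ version of the argument of \cite{FMP}.

Section \ref{prelim} collects notation and known results. Section \ref{projection} constructs $Q$ and proves its properties. Section \ref{proofs} relates them to the deficit and proves the results above.

\section{Review of Known Results}\label{prelim}
\subsection{Anisotropic quantities}
The perimeter $\Phi_L(E)$ is translation invariant, increasing and Minkowski additive in $L$, and it is submodular in $E$. It does not increase when $E$ is intersected with a convex set, and $\Phi_{AL}(AE)=|\det A|\,\Phi_L(E)$ for invertible linear $A$. Every $E$ is an $L^1$ limit of bounded smooth open sets along which $\Phi_L$ converges. For convex $Q$,
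\[
\Phi_L(Q)=\int h_L\,dS_Q=nV(Q[n-1],L),
\]
where $V(\cdots)$ denotes the mixed volume.

Let $\Ko$ be the class of convex bodies with the origin in their interior. For $Q\in\Ko$ put $\gamma_Q(E)=\int_E\|x\|_Q^{-1}dx$. Then
\begin{equation}\label{holder}
(n-1)\gamma_Q(E)\leq n|Q|^{1/n}|E|^{(n-1)/n}
\end{equation}
for every measurable $E$, with equality for $E=Q$. Since $\Div(x/\|x\|_Q)=(n-1)/\|x\|_Q$, and since the integrand in \eqref{defW} equals $(1_E-1_Q)(1-1/\|x\|_Q)$, we have
\begin{equation}\label{identities}
\Omega_Q(E)=\Phi_Q(E)-(n-1)\gamma_Q(E),\qquad \W(E,Q)=|E|+\frac{|Q|}{n-1}-\gamma_Q(E).
\end{equation}
Both quantities are continuous in $Q\in\Ko$ for the Hausdorff distance. The integrand defining $\Omega_Q(E)$ is non-negative.

\begin{lem}\label{L1}
For $Q\in\Ko$ and $0<s\leq1/(2n)$ we have $|E\Delta Q|\leq3ns|Q|+\W(E,Q)/s$. In particular, $\W(E,Q)\leq10^{-4}|E|/n$ implies $|E\Delta Q|\leq|E|/20$.
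\end{lem}
\begin{proof}
The set where $|1-1/\|x\|_Q|<s$ has volume $\big((1-s)^{-n}-(1+s)^{-n}\big)|Q|\leq3ns|Q|$. For the last claim take $s=1/(100n)$ and use $|Q|\leq|E|+|E\Delta Q|$.
\end{proof}

The Wulff inequality contains the following relative isoperimetric inequality. Its constant depends neither on the body nor on the dimension.

\begin{lem}\label{relative}
Let $k\geq1$, let $L\subset\R^k$ be a convex body, and let $A\subset\R^k$ have finite perimeter. Then
\[
\int_{\partial^*A\cap\Int L}\big(h_L(\nu_A)-x\cdot\nu_A\big)\,d\HH^{k-1}\geq\frac{|L\cap A|\,|L\setminus A|}{|L|}.
\]
\end{lem}
\begin{proof}
Let $G=A\cap L$, and assume $|G|>0$. At almost every point of $\partial^*G\cap\partial L$ we have $\nu_G=\nu_L$, and so $h_L(\nu_G)=x\cdot\nu_G$. Hence the left side equals $\Phi_L(G)-k|G|$. With $\theta=|G|/|L|$, the Wulff inequality bounds this from below by
\[
k|G|(\theta^{-1/k}-1)\geq|G|\log(1/\theta)\geq|G|(1-\theta).\qedhere
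\]
\end{proof}

\subsection{Results from the literature}
The first result is due to De Philippis and Goldman; see \cite{CC} for earlier work. It involves no volume constraint.

\begin{thm}[\cite{DPG}]\label{convexmin}
Let $L\in\Ko$ have smooth boundary with positive curvature, so that $h_L$ is a smooth uniformly elliptic surface tension. Let $g:\R^n\to\R$ be smooth, convex and coercive. Then $\Phi_L(F)+\int_Fg$ has a minimizer among sets $F$ of finite perimeter and finite volume, and every minimizer is convex.
\end{thm}

\begin{thm}[\cite{Brenier,Caffarelli}]\label{brenier}
Let $E$ be a bounded smooth open set and $K$ a convex body with $|K|=|E|$. There is a Lipschitz convex function $\varphi$ on $\R^n$ whose gradient pushes Lebesgue measure on $E$ forward to Lebesgue measure on $K$. In $E$ the function $\varphi$ is smooth and $\det\nabla^2\varphi=1$.
\end{thm}

We use the following facts about convex bodies.
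\begin{enumerate}[label=(C\arabic*)]
\item The sequence $j\mapsto\log V(K[j],Q[n-j])$ is concave, and $N\mapsto V(N[n-1],Q)^{1/(n-1)}$ is superadditive under Minkowski addition. These are the Alexandrov--Fenchel and general Brunn--Minkowski inequalities \cite[Sections 7.3--7.4]{Schneider}.
\item If $K$ has centroid $0$, every half-space containing $0$ contains at least $|K|/e$ of the volume of $K$ \cite{Grunbaum}.
\item If $K$ has centroid $0$, a linear image of $K$ lies between $B_1$ and $B_n$ \cite[Theorem 4.1]{KLS}.
\item If $B_1\subset K\subset B_n$ and $|Q\Delta K|\leq|K|/2$, then the Hausdorff distance satisfies $d_H(Q,K)^n\leq C(n)|Q\Delta K|$; see \cite{Groemer}.
\end{enumerate}

\section{Projection onto Convex Bodies}\label{projection}
This section proves the following statement. The deficit plays no role in it, and $K$ serves only to provide compactness.

\begin{prop}\label{proj}
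Let $K$ have centroid $0$ and suppose that $\W(E,K)<10^{-4}|E|/n$. Then $\W(E,\cdot)$ has a minimizer $Q$ in $\Ko$ such that, with $\ell=\W(E,Q)$,
\begin{enumerate}[label=\alph*)]
\item $|Q|=|E|-\ell$ and $\Omega_Q(E)=\Phi_Q(E)-n|Q|$;
\item $|E\Delta Q|\leq8\,\Omega_Q(E)+\ell$;
\item $\Phi_L(Q)\leq\Phi_L(E)$ for every convex body $L$.
\end{enumerate}
\end{prop}

\subsection{A linear estimate on facet cones}

\begin{lem}\label{cones}
Let $Q\in\Ko$ be a polytope, let $\Sigma_1,\dots,\Sigma_N$ be the open cones over its facets, and let $d\mu=dx/\|x\|_Q$. Then for every $E$,
\[
\sum_{i=1}^N\min\big\{\mu(\Sigma_i\cap E\setminus Q),\ \mu(\Sigma_i\cap Q\setminus E)\big\}\leq4\,\Omega_Q(E).
\]
\end{lem}
\begin{proof}
By \eqref{holder}, \eqref{identities} and approximation we may assume that $E$ is bounded, open and smooth. Fix a facet $F$ at distance $d_F$ from the origin, with cone $\Sigma$. Write $\bar x=x/\|x\|_Q$ and
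\[
\omega=\int_{\partial E\cap\Sigma}\big(h_Q(\nu_E)-\bar x\cdot\nu_E\big)\,d\HH^{n-1}.
\]
It suffices to bound the minimum associated with $\Sigma$ by $4\omega$. In the coordinates $x=ry$, with $r>0$ and $y\in F$, we have $d\mu=d_F\,r^{n-2}\,dr\,d\HH^{n-1}(y)$. Set
\[
A_r=\{y\in F: ry\in E\},\qquad\theta(r)=\frac{\HH^{n-1}(A_r)}{\HH^{n-1}(F)},\qquad d\lambda=d_F\HH^{n-1}(F)\,r^{n-2}dr.
\]
The two quantities in the minimum are $\int_1^\infty\theta\,d\lambda$ and $\int_0^1(1-\theta)\,d\lambda$.

\noindent\textit{Step 1: Directions parallel to $F$.} Since $F\subset Q$, the integrand of $\omega$ is at least $h_{F-\bar x}(\nu_E)$. This depends only on the component of $\nu_E$ parallel to $F$. Slicing $\partial E$ by hyperplanes parallel to $F$, the coarea formula gives
\[
\omega\geq d_F\int_0^\infty r^{n-2}\int_{\partial A_r\cap\operatorname{relint}F}h_{F-y}(\nu_{A_r})\,d\HH^{n-2}(y)\,dr.
\]
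By Lemma \ref{relative} in dimension $n-1$,
\begin{equation}\label{tangential}
\int_0^\infty\theta(1-\theta)\,d\lambda\leq\omega.
\end{equation}

\noindent\textit{Step 2: The radial direction.} Since $h_Q\geq0$, the integrand of $\omega$ is also at least the negative part of $\bar x\cdot\nu_E$. The map $x\mapsto\bar x$ from $\partial E\cap\Sigma$ to $F$ has Jacobian $|\bar x\cdot\nu_E|/(d_Fr^{n-1})$, and almost every ray meets $\partial E$ transversally. Let $r_*(y)$ be the last $r>0$ at which the ray through $y$ enters $E$, with $r_*(y)=0$ if there is none. The area formula gives
\[
\omega\geq d_F\int_Fr_*^{\,n-1}\,d\HH^{n-1}.
\]
Let $\rho(y)=\sup\{r>0:ry\in E\}$, with $\sup\emptyset=0$, and let $\hat\theta(r)$ be the fraction of $F$ on which $\rho>r$. Then $\hat\theta$ is non-increasing and $\hat\theta\geq\theta$. If $r<\rho(y)$ and $ry\notin E$, then $r\leq r_*(y)$. Therefore
\begin{equation}\label{radial}
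\int_0^\infty(\hat\theta-\theta)\,d\lambda\leq\frac{d_F}{n-1}\int_Fr_*^{\,n-1}\,d\HH^{n-1}\leq\omega.
\end{equation}

\noindent\textit{Step 3: Conclusion.} If $\hat\theta(1)\leq1/2$, then $\theta\leq2\theta(1-\theta)$ on $(1,\infty)$, and $\int_1^\infty\theta\,d\lambda\leq2\omega$ by \eqref{tangential}. Otherwise $1\leq2\hat\theta$ on $(0,1)$, so there
\[
1-\theta\leq2\theta(1-\theta)+2(\hat\theta-\theta).
\]
Now \eqref{tangential} and \eqref{radial} give $\int_0^1(1-\theta)\,d\lambda\leq4\omega$.
\end{proof}

\subsection{Monotonicity of anisotropic perimeters}
The competitor in the next proof is a step of the Almgren--Taylor--Wang scheme \cite{ATW}, with the gauge of $Q$ in place of the distance function.

\begin{lem}\label{monotone}
If $Q$ minimizes $\W(E,\cdot)$ in $\Ko$, then $\Phi_L(Q)\leq\Phi_L(E)$ for every convex body $L$.
\end{lem}
\begin{proof}
By translation and approximation we may take $L$ as in Theorem \ref{convexmin}. Let $q=\|\cdot\|_Q$. If $q'$ is the gauge of another body in $\Ko$, then so is $(1-s)q+sq'$ for $s\in[0,1]$. Differentiating the second identity in \eqref{identities} at $s=0$ gives
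\begin{equation}\label{firstorder}
\int_Q\frac{q'-q}{q^2}\,dx\leq\int_E\frac{q'-q}{q^2}\,dx.
\end{equation}

\noindent\textit{Step 1: The competitor.} For $t>0$ consider
\[
J_t(F)=\Phi_L(F)+\frac1t\int_F(q-1)\,dx.
\]
Mollifying $q$ with an even kernel gives smooth convex functions which lie above $q$ and converge to it uniformly. The corresponding minimizers are convex by Theorem \ref{convexmin}. They lie in $Q$, since otherwise intersecting with $Q$ would lower the energy. By compactness and lower semicontinuity, $J_t$ has a convex minimizer $F_t\subset Q$.

Comparison with $Q$ gives $\int_{Q\setminus F_t}(1-q)\leq t\Phi_L(Q)$. Hence $F_t\to Q$ as $t\to0$, first in $L^1$ and then, by convexity, in the Hausdorff distance. For small $t$ we thus have $F_t\in\Ko$. Its gauge satisfies $q_t\geq q$, and $\kappa_t:=\sup(q_t/q)^2\to1$. Define
\[
H_t=\frac{q_t-q}{t\,q_t^2}\geq0.
\]

\noindent\textit{Step 2: Two consequences of minimality.} We claim that
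\begin{equation}\label{calibration}
\int_{F_t}H_t\,dx=\Phi_L(F_t),\qquad\int_EH_t\,dx\leq\Phi_L(E).
\end{equation}
Differentiating $J_t(\lambda F_t)$ at $\lambda=1$ gives
\[
(n-1)\,t\,\Phi_L(F_t)=n|F_t|-(n+1)\int_{F_t}q=\int_{S^{n-1}}\big(q_t^{-n}-q\,q_t^{-n-1}\big)\,d\HH^{n-1}.
\]
In polar coordinates this is the first claim.

For the second, let $m$ be positive, locally Lipschitz and $(1-n)$-homogeneous on $\R^n\setminus\{0\}$. The set $\{m\geq1\}$ is star-shaped, with radial function $m^{1/(n-1)}$. Its vector area element in the radial parametrization is $-\nabla m/(n-1)$, so
\[
\Phi_L(\{m\geq1\})=\frac1{n-1}\int_{S^{n-1}}h_L(-\nabla m)\,d\HH^{n-1}.
\]
Given $0\leq u\in C_c^\infty(\R^n)$ and $s\geq0$, put
\[
m_u(x)=(n-1)\int_0^\infty u(rx)\,r^{n-2}\,dr,\qquad F^s=\{q_t^{1-n}+s\,m_u\geq1\}.
\]
Since $\nabla m_u(x)=(n-1)\int_0^\infty\nabla u(rx)\,r^{n-1}dr$, the sublinearity of $h_L$ gives
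\[
\Phi_L(F^s)\leq\Phi_L(F_t)+s\int_{\R^n}h_L(-\nabla u)\,dx.
\]
On the other hand, in polar coordinates,
\[
\frac{d}{ds}\Big|_{s=0}\frac1t\int_{F^s}(q-1)\,dx=-\frac1{n-1}\int_{S^{n-1}}H_t\,m_u\,d\HH^{n-1}=-\int_{\R^n}H_t\,u\,dx.
\]
As $J_t(F^s)\geq J_t(F_t)$, we obtain $\int H_tu\leq\int h_L(-\nabla u)$. Let $u\to1_E$ almost everywhere, with $\int h_L(-\nabla u)\to\Phi_L(E)$. Fatou's lemma gives the second claim.

\noindent\textit{Step 3: Conclusion.} Combining \eqref{calibration} with \eqref{firstorder} for $q'=q_t$,
\[
\Phi_L(F_t)=\int_{F_t}H_t\leq\frac1t\int_Q\frac{q_t-q}{q^2}\leq\frac1t\int_E\frac{q_t-q}{q^2}\leq\kappa_t\int_EH_t\leq\kappa_t\Phi_L(E).
\]
The lemma follows as $t\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proj}]
If $Q\in\Ko$ and $\W(E,Q)\leq10^{-4}|E|/n$, then $|Q\Delta K|\leq|K|/9$ by Lemma \ref{L1}. Consider the family of all convex bodies satisfying this last inequality. It is contained in $\Ko$ by (C2). Its members have bounded volume and meet $K$ in a set containing a ball of fixed radius. So they are uniformly bounded, and the family is compact.

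Fix a dense sequence $(\nu_i)$ in $S^{n-1}$. Let $\mathcal P_j\subset\Ko$ consist of the polytopes whose facet normals are among $\nu_1,\dots,\nu_j$. These classes are closed in $\Ko$ and increasing, and their union is dense. Hence for large $j$ there is a minimizer $Q_j$ of $\W(E,\cdot)$ in $\mathcal P_j$, and a subsequence converges to a minimizer $Q$ in $\Ko$.

Fix a facet $F$ of $Q_j$ and use the notation of Lemma \ref{cones}. Replace $d_F$ by $e^sd_F$, keeping the hyperplanes of the other facets fixed. At $s=0$ the derivative of $\gamma_{Q_j}(E)$ is $\mu(E\cap\Sigma)$, and that of $|Q_j|$ is $d_F\HH^{n-1}(F)=(n-1)\mu(Q_j\cap\Sigma)$. By \eqref{identities} and minimality, $\mu(E\cap\Sigma)=\mu(Q_j\cap\Sigma)$. The two entries of each minimum in Lemma \ref{cones} are therefore equal, so $\gamma_{Q_j}(E\Delta Q_j)\leq8\,\Omega_{Q_j}(E)$. In the limit,
\[
\gamma_Q(E\Delta Q)\leq8\,\Omega_Q(E).
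\]
Integrating $1\leq1/\|x\|_Q+|1-1/\|x\|_Q|$ over $E\Delta Q$ proves b).

Differentiating $\W(E,\lambda Q)$ at $\lambda=1$ gives $(n-1)\gamma_Q(E)=n|Q|$, and a) follows from \eqref{identities}. Part c) is Lemma \ref{monotone}.
\end{proof}

\section{Proof of the Main Results}\label{proofs}
\subsection{With small weighted distance}
We first prove the linear estimate with an additional error $\ell$.

\begin{prop}\label{linear}
In the setting of Proposition \ref{proj}, suppose that $\varepsilon:=\delta_K(E)+\ell/|E|\leq1/(8n)$. Then
\[
\delta_K(Q)\leq\frac{\varepsilon}{1-\varepsilon},\qquad|E\Delta Q|+\Omega_Q(E)\leq Cn^2\varepsilon|E|.
\]
\end{prop}

The proof rests on the fact that a convex body of small deficit can replace $K$ as the Wulff shape.

\begin{lem}[Change of Wulff shape]\label{triangle}
Let $K$ and $Q$ be convex bodies with $\delta_K(Q)\leq1/(4n)$. Then $\delta_Q(K)\leq2n\,\delta_K(Q)$, and for every $E$,
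\[
\delta_Q(E)\leq2n\,\delta_K(E)+8n\,\delta_K(Q).
\]
\end{lem}
\begin{proof}
We may assume $|K|=|Q|=1$ and $Q\in\Ko$. Put $\delta'=\delta_Q(K)$. The concave sequence in (C1) takes the values $0$, $\log(1+\delta_K(Q))$ and $\log(1+\delta')$ at $j=0$, $1$ and $n-1$. Hence $1+\delta'\leq(1+\delta_K(Q))^{n-1}$, which gives $\delta'\leq2n\,\delta_K(Q)\leq1/2$.

For $\sigma\geq0$ let $N_\sigma=\{z:z+\sigma Q\subset K\}$. These are the superlevel sets of
\[
\tau(z)=\min_{\nu\in S^{n-1}}\frac{h_K(\nu)-z\cdot\nu}{h_Q(\nu)},
\]
and $h_Q(-\nabla\tau)=1$ almost everywhere. By the coarea formula, $|K\setminus N_s|=\int_0^s\Phi_Q(N_\sigma)\,d\sigma$. Define $b\geq1$ by $b^{n-1}=1+\delta'=V(K[n-1],Q)$. Since $N_\sigma+\sigma Q\subset K$, (C1) gives $\Phi_Q(N_\sigma)\leq n(b-\sigma)^{n-1}$ for $\sigma\leq1$. Taking $s=1/(2n)$, we get
\[
|N_s|\geq1-\big(b^n-(b-s)^n\big).
\]
The derivative of the bracket in $b$ is at most $n(n-1)s\,b^{n-2}=\frac12(n-1)b^{n-2}$. So the bracket exceeds its value at $b=1$ by at most $\delta'/2$. As $(1-s)^n\geq1/2$,
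\[
|N_s|\geq(1-s)^n-\frac{\delta'}2\geq(1-s)^n(1-\delta'),\qquad\text{whence}\qquad|N_s|^{1/n}\geq1-s-\frac{2\delta'}n.
\]
Finally, $N_s+sQ\subset K$ implies $\Phi_K(E)\geq\Phi_{N_s}(E)+s\Phi_Q(E)$. The Wulff inequality for $N_s$ turns this into
\[
1+\delta_K(E)\geq|N_s|^{1/n}+s\big(1+\delta_Q(E)\big)\geq1-\frac{2\delta'}n+\frac{\delta_Q(E)}{2n}.
\]
Thus $\delta_Q(E)\leq2n\,\delta_K(E)+4\delta'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By parts a) and c) of Proposition \ref{proj},
\[
1+\delta_K(Q)\leq\frac{1+\delta_K(E)}{1-\ell/|E|},
\]
which gives the first claim. In particular $\delta_K(Q)\leq2\varepsilon\leq1/(4n)$, so $\delta_Q(E)\leq18n\varepsilon$ by Lemma \ref{triangle}. Using a) again,
\[
\Omega_Q(E)=\Phi_Q(E)-n|Q|\leq n|E|\big(1+\delta_Q(E)\big)-n|Q|=n|E|\delta_Q(E)+n\ell\leq19n^2\varepsilon|E|.
\]
Part b) completes the proof.
\end{proof}

\subsection{Control of the weighted distance}
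Since $\ell\leq\W(E,K)$, it remains to bound $\W(E,K)$ by the deficit.

\begin{prop}\label{quadratic}
Let $B_1\subset K\subset B_R$ with $R\geq n$. Let $|E|=|K|=V$ and $D=\Phi_K(E)-nV$. If $n^2R^2D<cV$, then after a translation of $E$,
\[
\W(E,K)\leq CR^3D.
\]
\end{prop}
\begin{proof}
By \eqref{holder} and \eqref{identities}, the infimum of $\W(E-y,K)$ over $y$ is attained and depends continuously on $E$ in $L^1$. So we may assume that $E$ is bounded, open and smooth. We write $\|\cdot\|=\|\cdot\|_K\leq|\cdot|$, $\nu=\nu_E$ and $h=h_K(\nu)\in[1,R]$. Boundary integrals are taken with respect to $\HH^{n-1}$.

\noindent\textit{Step 1: The transport map.} Let $T=\nabla\varphi$ be given by Theorem \ref{brenier}. Then $T\in W^{1,1}(E)$, and its trace takes values in $K$. On $\partial E$ put
\[
b=h-T\cdot\nu\geq(1-\|T\|)h\geq0.
\]
If $\lambda_i$ are the eigenvalues of $\nabla T$, the divergence theorem gives
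\[
D=\int_E\sum_i(\lambda_i-1-\log\lambda_i)+\int_{\partial E}b.
\]
Let $M$ be the Hilbert--Schmidt norm of $\nabla T-\mathrm{Id}$. From $t-1-\log t\geq(t-1)^2/(2\max\{1,t\})$ we get
\begin{equation}\label{transport}
\int_E\min\{M^2,M\}\leq4D,\qquad\int_{\partial E}b\leq D.
\end{equation}

\noindent\textit{Step 2: Poincar\'e and trace inequalities with an error.} Let $u\in W^{1,1}(E)$ with $0\leq u\leq1$, and put $a(t)=|\{u>t\}|/V$. Apply the coarea formula and \eqref{wulff} to the extensions by zero of $u$ and $1-u$. This gives
\begin{align*}
R\int_E|\nabla u|+\int_{\partial E}uh&\geq nV\int_0^1a^{1-1/n}\,dt,\\
R\int_E|\nabla u|+\int_{\partial E}(1-u)h&\geq nV\int_0^1(1-a)^{1-1/n}\,dt.
\end{align*}
Since $\int_{\partial E}h=nV+D$, the second line yields
\begin{equation}\label{trace}
\int_{\partial E}uh\leq D+n\int_Eu+R\int_E|\nabla u|.
\end{equation}
For $a\leq1/2$ we have
\[
n\big(a^{1-1/n}+(1-a)^{1-1/n}-1\big)\geq-a\log a-(1-a)\log(1-a)\geq a.
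\]
So the sum of the two lines yields
\begin{equation}\label{poincare}
\int_Eu\leq D+2R\int_E|\nabla u|\qquad\text{whenever }|\{u>0\}|\leq V/2.
\end{equation}

\noindent\textit{Step 3: The displacement.} Translate $E$ so that each component $f_i$ of $T(x)-x$ has median zero in $E$. Let $U=\sum_i\min\{f_i^2,1\}\leq n$. Summing \eqref{poincare} over the $2n$ functions $\min\{(f_i)_\pm^2,1\}$ gives
\[
\int_EU\leq2nD+4R\int_EU^{1/2}M.
\]
We have $4RU^{1/2}M\leq U/2+8R^2M^2$ where $M\leq1$, and $4RU^{1/2}M\leq4R^2M$ elsewhere. By \eqref{transport}, $\int_EU\leq CR^2D$.

Let $w=\min\{|T-x|,1\}$. Then $w^2\leq U$ and
\[
R|\nabla w^2|\leq2RwM\leq w^2+2R^2\min\{M^2,M\}.
\]
With $X=nR^2D$, inequality \eqref{trace} now gives
\begin{equation}\label{displacement}
\int_Ew^2\leq CR^2D,\qquad\int_{\partial E}w^2h\leq CX.
\end{equation}
On $\partial E$ we have $\min\{|1-\|x\||,1\}\leq(1-\|T\|)+w$. Where $x\cdot\nu<0$ we have $b\geq h-|T-x|$, and hence $h\leq2b+4w^2h$. Therefore
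\begin{equation}\label{boundary}
\int_{\partial E}\min\{(1-\|x\|)^2,1\}\,h+\int_{\partial E\cap\{x\cdot\nu<0\}}h\leq CX.
\end{equation}

\noindent\textit{Step 4: Holes and distant parts.} Since $w=1$ on $E\setminus2K$, we have $|E\setminus2K|\leq CR^2D$.

Let $r=1-1/(2n)$. The points of $E$ with $\|T\|\leq1-1/n$ have measure at least $V/4$. By \eqref{displacement}, those with $w>1/(2n)$ have measure at most $Cn^2R^2D\leq V/8$, if $c$ is small. Hence $|E\cap rK|\geq V/8$, and Lemma \ref{relative} gives
\[
|rK\setminus E|\leq8\int_{\partial E\cap\Int(rK)}(rh-x\cdot\nu).
\]
Where $w<1$, the integrand satisfies
\[
rh-x\cdot\nu=b-\frac h{2n}+(T-x)\cdot\nu\leq b+\Big(w-\frac1{2n}\Big)h\leq b+\frac n2w^2h.
\]
Where $w=1$, it is at most $h+R\leq2Rw^2h$. We conclude that
\begin{equation}\label{holes}
|rK\setminus E|\leq CRX.
\end{equation}

\noindent\textit{Step 5: Integration by parts.} Define
\[
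\chi(s)=\frac1{n-1}-\frac sn-\frac{s\min\{r^{-n},s^{-n}\}}{n(n-1)}\quad\text{for }0<s\leq2,\qquad\chi(s)=\chi(2)\quad\text{for }s>2.
\]
Then $\chi(1)=\chi'(1)=0$, and $\chi''(s)=-s^{-n-1}\in[-4,0]$ on $(r,2)$. On $(0,r]$ the function $\chi$ is affine and decreasing. Consequently
\begin{equation}\label{chi}
-2\min\{(1-s)^2,1\}\leq\chi(s)\leq\frac1{n-1},\qquad\chi(2)\leq0.
\end{equation}
The bounded field $Z=\chi(\|x\|)\,x/\|x\|$ belongs to $W^{1,1}_{\rm loc}$ and vanishes on $\partial K$. Its divergence is $\chi'(s)+(n-1)\chi(s)/s$ at $s=\|x\|$. This is non-positive outside $2K$, while in $2K$
\[
\Div Z=\frac1{\|x\|}-1-\frac{r^{-n}}{n-1}1_{rK}.
\]
Since $\W(E,K)=\int(1_K-1_E)(1/\|x\|-1)$ and $r^{-n}\leq2$, it follows that
\[
\W(E,K)\leq-\int_{\partial E}Z\cdot\nu+\frac2{n-1}|rK\setminus E|+|E\setminus2K|.
\]
Where $\chi\leq0$ we have $-Z\cdot\nu\leq|\chi|h$. Where $\chi>0$, the quantity $-Z\cdot\nu$ is positive only if $x\cdot\nu<0$, and it is then at most $Rh/(n-1)$. By \eqref{boundary}, \eqref{holes} and \eqref{chi}, we obtain $\W(E,K)\leq CRX/n=CR^3D$.
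\end{proof}

\subsection{Proofs of the theorems}
The three theorems are unaffected by translating or dilating $K$, and by applying one linear map to both $K$ and $E$. By (C3) we may therefore assume that
\begin{equation}\label{normal}
K\text{ has centroid }0,\qquad B_1\subset K\subset B_n,\qquad|E|=|K|=V.
\end{equation}
Write $\delta=\delta_K(E)$. If $\delta\leq cn^{-5}$, Proposition \ref{quadratic} with $R=n$ and $D=n\delta V$ lets us translate $E$ so that
\begin{equation}\label{Wbound}
\W(E,K)\leq Cn^4\delta V.
\end{equation}

\begin{proof}[Proof of Theorem \ref{structure}]
If $c$ is small, then by \eqref{Wbound} Propositions \ref{proj} and \ref{linear} apply, with $\ell\leq Cn^4\delta V$ and $\varepsilon\leq Cn^4\delta$. Their conclusions are i), ii) and iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a convex body $Q$ define
\[
Q^K=\bigcap_{\nu\in\spt S_K}\{x:x\cdot\nu\leq h_Q(\nu)\}.
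\]
This is a convex body, since $\spt S_K$ lies in no closed hemisphere. It is parallel to $K$, contains $Q$, and has the same support function as $Q$ on $\spt S_K$. Thus $\Phi_{Q^K}(K)=\Phi_Q(K)$, that is,
\begin{equation}\label{parallel}
|Q^K|^{1/n}\big(1+\delta_{Q^K}(K)\big)=|Q|^{1/n}\big(1+\delta_Q(K)\big).
\end{equation}
In particular $K^K=K$. So if $\delta\geq cn^{-6}$, we may take $P=K$.

Otherwise let $Q$ be given by Theorem \ref{structure}. Lemma \ref{triangle} gives $\delta_Q(K)\leq Cn^5\delta$, which is at most $1/(4n)$ if $c$ is small. By \eqref{parallel},
\[
\delta_{Q^K}(K)\leq\delta_Q(K),\qquad|Q^K\setminus Q|\leq\big((1+\delta_Q(K))^n-1\big)|Q|\leq Cn^6\delta V.
\]
Hence $|E\Delta Q^K|\leq Cn^6\delta V$. Lemma \ref{triangle}, with $Q^K$ as the Wulff shape, gives $\delta_K(Q^K)\leq2n\,\delta_{Q^K}(K)\leq Cn^6\delta$. Let $P$ be the dilate of $Q^K$ about an interior point that has volume $V$. Then $|P\Delta Q^K|=\big|V-|Q^K|\big|\leq|E\Delta Q^K|$, and the theorem follows.
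\end{proof}

\begin{proof}[Proof of Theorem \ref{asymptotic}]
In this proof $\lesssim$ hides constants depending only on $n$. We may assume that $\delta>0$ is small, and we put $\eta=\delta^{1/(4n)}$.

\noindent\textit{Step 1: Truncation.} By \eqref{Wbound},
\[
|E\setminus(1+\eta/2)K|+|(1-\eta/2)K\setminus E|\lesssim\delta/\eta.
\]
Identify $E$ with its set of density points. By the coarea formula we can choose $r_+\in(1+\eta/2,1+\eta)$ and $r_-\in(1-\eta,1-\eta/2)$ so that $\partial(r_\pm K)$ meet $\partial^*E$ in $\HH^{n-1}$-null sets and
\[
\HH^{n-1}(\partial(r_+K)\cap E)+\HH^{n-1}(\partial(r_-K)\setminus E)\lesssim\delta/\eta^2.
\]
Let $G_+=E\setminus r_+K$, $G_-=r_-K\setminus E$ and $E'=(E\cap r_+K)\cup r_-K$. Splitting $\partial^*E$ along the two cuts gives
\[
\Phi_K(E')+\Phi_K(G_+)+\Phi_{-K}(G_-)\leq\Phi_K(E)+C(n)\delta/\eta^2.
\]
Apply \eqref{wulff} to each term on the left. For the first it gives $\Phi_K(E')\geq nV-n|G_+|$, where $|G_+|\lesssim\delta/\eta$. We find $|G_\pm|^{(n-1)/n}\lesssim\delta/\eta^2$, and so
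\begin{equation}\label{tails}
|E\Delta E'|\lesssim\delta^{1+1/(2n-2)}\leq\eta\delta.
\end{equation}
Next, $\Phi_K(E\cap r_+K)\leq\Phi_K(E)$. By submodularity and \eqref{wulff},
\[
\Phi_K(E')\leq\Phi_K(E)+\Phi_K(r_-K)-\Phi_K(r_-K\setminus G_-)\leq\Phi_K(E)+\frac n{r_-}|G_-|.
\]
Together with \eqref{tails}, this shows that $\delta_K(E')\leq(1+C(n)\eta)\delta$.

\noindent\textit{Step 2: Projection.} We have $\W(E',K)\leq\W(E,K)\lesssim\delta$. So Propositions \ref{proj} and \ref{linear} apply to $E'$ and give $Q$ with $|E'\Delta Q|\lesssim\delta$. By Lemma \ref{L1} with $s=\sqrt\delta$, we have $|E'\Delta K|\lesssim\sqrt\delta$. Then (C4) gives $d_H(Q,K)\lesssim\delta^{1/(2n)}\leq\eta$.

Both $E'$ and $Q$ thus lie between $(1-C(n)\eta)K$ and $(1+C(n)\eta)K$. Hence $|1-1/\|x\|_Q|\lesssim\eta$ on $E'\Delta Q$, and
\[
\ell=\W(E',Q)\lesssim\eta\,|E'\Delta Q|\lesssim\eta\delta.
\]
Proposition \ref{linear} therefore holds with $\varepsilon\leq(1+C(n)\eta)\delta$. It gives
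\[
\delta_K(Q)\leq(1+C(n)\eta)\delta,\qquad|E'\Delta Q|\leq Cn^2\delta V.
\]
Replacing $E'$ by $E$ and dilating $Q$ to volume $V$ changes the symmetric difference by at most $2|E\Delta E'|+\ell\lesssim\eta\delta$. This is absorbed if $\delta_0(n)$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{convexification}]
By the definition of $\check E$, we have $\Phi_{\check E}(E)=\Phi_{\check E}(\check E)=n|\check E|$. So
\[
0\leq\delta_{\check E}(E)=\big(|\check E|/|E|\big)^{(n-1)/n}-1\leq|\check E|/|E|-1.
\]
Apply Theorem \ref{main} with $K=\check E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strong}]
For the first claim we may assume \eqref{normal} and $0<\delta\leq cn^{-5}$. It then follows from \eqref{Wbound} and Lemma \ref{L1} with $s=(n^3\delta)^{1/2}$.

For the second, assume $B_1\subset K\subset B_R$ and $|E|=|K|=V$. By \eqref{identities},
\[
\Omega_K(E)=n\delta V+(n-1)\W(E,K).
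\]
If $n^3R^2\delta<c$, Proposition \ref{quadratic} gives $\beta_K(E)^2\leq CnR^3\delta$. Otherwise $\beta_K(E)^2\leq1+\delta\leq Cn^3R^2\delta$. Both bounds are at most $Cn^2R^3\delta$. The last claim is (C3).
\end{proof}

\begin{rem}\label{converse}
Let $Q\in\Ko$ satisfy $\delta_K(Q)\leq1/(8n^2)$. Then $\delta_Q(K)\leq1/(4n)$, so Lemma \ref{triangle} also applies with $K$ and $Q$ exchanged. Since $\delta_Q\leq\beta_Q^2$ by \eqref{holder}, every $E$ satisfies
\[
\delta_K(E)\leq2n\,\beta_Q(E)^2+16n^2\delta_K(Q).
\]
Combined with Theorem \ref{structure}, this characterizes low-energy states up to dimensional factors. A set has deficit $O(\delta)$ exactly when its squared oscillation is $O(\delta)$ with respect to some convex body of deficit $O(\delta)$. That body can be chosen within $O(\delta)$ of the set in volume.
\end{rem}

\begin{rem}\label{sharp}
Let $K=[0,1]^n$ and $A=[0,\frac13]\times[0,1]^{n-2}\times[1,1+t]$, and let $E=K\cup A\cup(A+\frac23e_1)$. Then $|E|=1+\frac23t$ and $\Phi_K(E)=n+\frac23(n+1)t$, so
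\[
\delta_K(E)=\frac{4t}{3n}+O(t^2).
\]
If $P$ is convex and $x\in\Int A$, then one of the points $x$, $x+\frac13e_1$, $x+\frac23e_1$ lies in $E\Delta P$. Hence $|E\Delta P|\geq t/3$. So the power of the deficit in Theorems \ref{main} and \ref{asymptotic} cannot be raised, and the constants multiplying it cannot be smaller than $n/4$. We do not know whether they can be taken of order $n$.
\end{rem}

\end{document}
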